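\documentclass[10pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}
\usepackage{hyperref}
\allowdisplaybreaks

\newtheorem{definition}{Definition}[section]
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{corollary}[definition]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[definition]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\e}{\varepsilon}
\newcommand{\dd}{\,\mathrm{d}}
\DeclareMathOperator{\sgn}{sgn}

\title{Sharp Maximal Regularity and Endpoint Oscillation Estimates for Nonlinear Mixed Local and Nonlocal Parabolic Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove maximal $L^q$-regularity, for all $1<q<\infty$, for nonlinear parabolic equations $\partial_tu+\N u=f$, where $\N$ is the first variation of a convex local, nonlocal or mixed energy with measurable, time-independent coefficients. The estimate is
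$\|\partial_tu-\N u\|_{q}\le (q^*-1)\|f\|_{q}$ with $q^*=\max\{q,q/(q-1)\}$.
It needs no ellipticity, growth or boundary regularity assumption, and covers the local and fractional $p$-Laplacians for every $p\ge1$. The constant is optimal already for the heat equation. For measure data we show that the time derivative satisfies the weak $(1,1)$ inequality with constant one, and we derive a pointwise Lipschitz type estimate in time. The proof compares the solution with that of an obstacle problem, once forward and once backward in time.
\end{abstract}

\section{Introduction}\label{section1}

This paper is concerned with the top order regularity of solutions to the problem
\begin{equation}\label{eq1}
\left\{\begin{aligned}
\partial_t u-\operatorname{div}\mathcal{A}(x,Du)+\mathcal{L}u&=\mu&&\text{in }\Omega_T=I\times\Omega,\\
u&=0&&\text{in }\big(I\times(\R^d\setminus\Omega)\big)\cup\big(\{0\}\times\Omega\big),
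\end{aligned}\right.
\end{equation}
where $I=(0,T)$, the set $\Omega\subset\R^d$ is bounded and open, and $\mu$ is a function or a finite signed Radon measure. The diffusion
$\N u:=-\operatorname{div}\mathcal{A}(x,Du)+\mathcal{L}u$
is the first variation of the energy
\begin{equation}\label{energy}
\E_0(u)=\int_\Omega F(x,Du)\dd x+\int_{\R^d}\int_{\R^d}\Psi\big(x,y,u(x)-u(y)\big)\dd x\dd y .
\end{equation}
Our only standing assumption is that $F$ and $\Psi$ are Carath\'eodory functions such that
\begin{equation}\label{structure}
F(x,\cdot)\ \text{and}\ \Psi(x,y,\cdot)\ \text{are convex, nonnegative, and vanish at the origin.}
\end{equation}
Either of them may be zero. The model case is
$F=b(x)|\xi|^{p}$ and $\Psi=K(x,y)|r|^{\tilde p}$,
with $p,\tilde p\ge1$ and measurable $b,K\ge0$. It contains $-\Delta+(-\Delta)^s$, the $p$-Laplacian, the fractional $p$-Laplacian, their sums with measurable coefficients, and the total variation flow.

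The aim of nonlinear potential theory is to recover, for such equations, the estimates that linear theory reads off from a fundamental solution. The linear estimates are of two kinds. Below the order of the equation they are given by fractional integrals. This part has been carried over to nonlinear equations with great success, starting with Kilpel\"ainen and Mal\'y \cite{KM}; for parabolic problems see \cite{DM,KuM,NNSW}, and for related gradient bounds see \cite{AM,BKK}. For mixed equations with quadratic growth and measurable coefficients, Ma, Xiong and Zhang \cite{MXZ} bounded $u$ by the caloric Riesz potential $\mathcal I_2^\mu$. They also proved that, up to an average and a tail of $u$,
\begin{equation}\label{MXZ}
|u(t,x)-u(\tau,y)|\lesssim\big[\mathcal I^\mu_{2-\gamma}(t,x;R)+\mathcal I^\mu_{2-\gamma}(\tau,y;R)\big]\big(|t-\tau|^{\frac12}+|x-y|\big)^\gamma
\end{equation}
for $\gamma$ below a small De Giorgi--Nash exponent.

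At the order of the equation, which corresponds to $\gamma=2$, potentials give way to singular integrals. The basic linear statement is then \emph{maximal regularity}: if $\mu\in L^q$, each of the two terms $\partial_tu$ and $\N u$ belongs to $L^q$. Two classical theorems provide it without any smoothness of the coefficients. The theorem of Brezis \cite{Bre} allows every convex energy, but only $q=2$. The theorem of Lamberton \cite{Lam} allows every $q\in(1,\infty)$, but only linear operators. For the evolutionary $p$-Laplacian, Cianchi and Maz'ya \cite{CM20} developed the second order theory with $L^2$ data, and bounds on $\partial_tu$ are available for special right-hand sides, for instance time-independent ones \cite{BC81,HLZ}. On nonlinear Calder\'on--Zygmund theory for elliptic measure data problems we refer to \cite{AKM,DKM}. We are not aware of a proof that $\partial_tu-\Delta_pu\in L^q$ implies $\partial_tu\in L^q$ when $p\ne2$ and $q\neq2$.

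We show that maximal regularity holds for all the energies \eqref{energy} and all $q\in(1,\infty)$, and we find the best constant. Let us first fix the notions of solution.

\begin{definition}\label{def:sol}
Let $\E$ be the lower semicontinuous envelope in $L^2(\Omega)$ of the functional that equals $\E_0$ on $C^1_c(\Omega)$ and $+\infty$ elsewhere, and let $\partial\E$ be its subdifferential.
\begin{itemize}
\item[\rm(i)] For $f\in L^2(\Omega_T)$, the energy solution with datum $f$ is the unique $u\in W^{1,2}(I;L^2(\Omega))$ such that $u(0)=0$ and $f(t)-\partial_tu(t)\in\partial\E(u(t))$ for a.e. $t$.
\item[\rm(ii)] For $f\in L^1(\Omega_T)$, the solution with datum $f$ is the limit in $C(\bar I;L^1(\Omega))$ of the energy solutions with data $f_j\in L^2(\Omega_T)$, where $f_j\to f$ in $L^1(\Omega_T)$.
\item[\rm(iii)] For a measure $\mu$ of total variation $\|\mu\|$, a SOLA (solution obtained as limit of approximations) is an a.e. finite function which is the a.e. limit of energy solutions whose data satisfy $f_j\overset{*}{\rightharpoonup}\mu$ and $\limsup_j\|f_j\|_{L^1(\Omega_T)}\le\|\mu\|$.
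\end{itemize}
In cases {\rm(i)} and {\rm(ii)} we write $\N u:=f-\partial_tu$.
\end{definition}

Lemma \ref{lem:Brezis} and \eqref{L1contr} below justify (i) and (ii). Under the usual growth and ellipticity conditions, energy solutions are the usual weak solutions. Our main result is the following.

\begin{theorem}\label{thm:MR}
Assume \eqref{structure}. Let $1<q<\infty$ and $q^*=\max\{q,\frac q{q-1}\}$, and let $u$ be the solution of \eqref{eq1} with datum $f\in L^q(\Omega_T)$. Then $\partial_tu$ and $\N u$ belong to $L^q(\Omega_T)$, and
\begin{equation}\label{eq:MR}
\|\partial_tu-\N u\|_{L^q(\Omega_T)}\le(q^*-1)\,\|f\|_{L^q(\Omega_T)} .
\end{equation}
In particular, $\|\partial_tu\|_{L^q(\Omega_T)}$ and $\|\N u\|_{L^q(\Omega_T)}$ are at most $\frac{q^*}{2}\|f\|_{L^q(\Omega_T)}$.
\end{theorem}

The constant does not depend on the operator, the domain or the dimension. The estimate is linear even when the equation has no homogeneity, and there is no critical exponent $p$. We prove it for every nonlinear Dirichlet form on a $\sigma$-finite measure space (Theorem \ref{thm:abstract}), so Neumann problems, unbounded domains and graphs are included as well.

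For measure data one cannot expect $\partial_tu\in L^1$, as the heat kernel shows. The next theorem gives the correct substitute. Its compactness assumption follows from Rellich's theorem if $F\ge c|\xi|^p$ or $\Psi\ge c|r|^p|x-y|^{-d-sp}$ for some $c>0$, $p\ge1$ and $s\in(0,1)$.

\begin{theorem}\label{thm:measure}
Assume \eqref{structure}, and that the sublevel sets of $\E$ are relatively compact in $L^1(\Omega)$. Let $u$ be a SOLA of \eqref{eq1}.
\begin{itemize}
\item[\rm(i)] For every $\lambda>0$ there is an energy solution $v$, with datum $\zeta$, such that
\[
|\zeta|\le\lambda,\qquad\|\zeta\|_{L^1(\Omega_T)}\le\|\mu\|,\qquad\lambda\,|\{u\ne v\}|\le\|\mu\| .
\]
\item[\rm(ii)] For a.e. $x$, the function $u(\cdot,x)$ has an approximate derivative $\partial_t^{\rm ap}u$ at a.e. $t$, and
\begin{equation}\label{eq:weak}
\lambda\,\big|\{|\partial_t^{\rm ap}u|\ge\lambda\}\big|\le\|\mu\|\qquad\text{for all }\lambda>0 .
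\end{equation}
\item[\rm(iii)] There is a measurable $G:\Omega_T\to[0,\infty]$ with $\sup_{\lambda>0}\lambda|\{G>\lambda\}|\le C\|\mu\|$, where $C$ is an absolute constant, such that for a.e. $x\in\Omega$ and all $t\neq\tau$ in $I$,
\begin{equation}\label{eq:osc}
|u(t,x)-u(\tau,x)|\le\big[G(t,x)+G(\tau,x)\big]\,|t-\tau| .
\end{equation}
\end{itemize}
\end{theorem}

Inequality \eqref{eq:osc} is the endpoint $\gamma=2$ of \eqref{MXZ} in the time direction, with a weak-$L^1$ function in place of the divergent potential $\mathcal I_0^\mu$. Thus the De Giorgi--Nash exponent does not limit the regularity in time.

The explicit constant in \eqref{eq:MR} allows us to multiply the diffusion by a factor that is only measurable in both $t$ and $x$. The admissible exponents are exactly those found for the planar Beltrami equation in \cite{Ast,AIS}.

\begin{theorem}\label{thm:factor}
Assume \eqref{structure}. Let $\Lambda>1$ and let $a:\Omega_T\to[\Lambda^{-1},\Lambda]$ be measurable. Suppose that $u\in W^{1,2}(I;L^2(\Omega))$ and $g\in L^2(\Omega_T)$ satisfy $u(0)=0$ and $g(t)\in\partial\E(u(t))$ for a.e. $t$. If
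\begin{equation}\label{range}
\frac{2\Lambda}{\Lambda+1}<q<\frac{2\Lambda}{\Lambda-1},
\end{equation}
then
\begin{equation}\label{eq:factor}
\|\partial_tu\|_{L^q(\Omega_T)}+\|g\|_{L^q(\Omega_T)}\le C(\Lambda,q)\,\|\partial_tu+a\,g\|_{L^q(\Omega_T)} .
\end{equation}
\end{theorem}

A second consequence concerns the homogeneous equation. Bounds of the following type are due to Stein \cite{Ste} for linear operators, to Brezis \cite{Bre} for $q=2$, and to B\'enilan and Crandall \cite{BC81} for operators that are homogeneous of degree different from one.

\begin{theorem}\label{thm:smooth}
Assume \eqref{structure} and let $1<q<\infty$. Let $u_0\in L^q(\Omega)$ belong to the $L^2$-closure of $\{\E<\infty\}$, and let $u$ be the gradient flow of $\E$ starting at $u_0$. Then for a.e. $t>0$,
\[
\|\partial_tu(t)\|_{L^q(\Omega)}\le\frac{q^*-1}{t}\,\|u_0\|_{L^q(\Omega)} .
\]
\end{theorem}

Theorems \ref{thm:MR} and \ref{thm:factor} cannot be improved, even for the simplest operators.

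\begin{theorem}\label{thm:sharp}
Let $\N=-\Delta+\vartheta(-\Delta)^s$ with $\vartheta\ge0$ and $s\in(0,1)$. For every nonempty $\Omega$ and every $q\in(1,\infty)$, the constant $q^*-1$ in \eqref{eq:MR} is the best possible, even among $u\in C_c^\infty(\Omega_T)$. If $q$ does not satisfy \eqref{range}, then \eqref{eq:factor} holds with no constant independent of $a$.
\end{theorem}

In particular, the parabolic singular integral $(\partial_t+\Delta)(\partial_t-\Delta)^{-1}$ has norm exactly $q^*-1$ on $L^q(\R^{d+1})$, in every dimension.

Let us describe the proof. Under \eqref{structure} alone there are no natural cylinders, so a covering argument is not available. We use instead the solution $v$ of the obstacle type problem $\partial_tv+\N v\in\lambda\sgn(u-v)$. It has a bounded datum and coincides with $u$ outside a small set. On the coincidence set $\partial_tu=\partial_tv$, but $\N u\neq\N v$ there in general, because $\N$ is nonlocal. A strong form of Kato's inequality controls this discrepancy with no loss in the constant. Together with the energy identity for $v$, this gives the range $q\le2$. The range $q>2$ is usually reached by duality, which has no meaning for a nonlinear equation. We reach it by reversing time, which exchanges $\N u+\partial_tu$ and $\N u-\partial_tu$, and then subtracting the energy identity for $u$.

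Several ingredients come from elsewhere. The obstacle problem is a parabolic version of partial balayage \cite{GS}, and its $L^1$ bound goes back to Brezis and Strauss \cite{BS}. The idea of using an obstacle problem in place of the Calder\'on--Zygmund decomposition is that of Ouyang, Spector and Stockdale \cite{OSS}, who treated Riesz transforms, and Guerra \cite{Gue} connected it with Burkholder's function for planar Hessians. (These two preprints are quoted from memory, and none of their results is used.) The special functions of Sections \ref{section3} and \ref{section4} are Burkholder's \cite{Bu84,Bu91}, and their integration over levels follows \cite{BMS}. The example for Theorem \ref{thm:sharp} is a staircase laminate, as in \cite{BSV}.

\begin{remark}
By Theorem \ref{thm:MR}, almost every time slice of $u$ solves an elliptic equation with $L^q$ datum, so elliptic estimates transfer directly to \eqref{eq1}. For example, let $\N=-\Delta_p$, let $\Omega$ be convex, and let $q>d\ge3$. The elliptic Lipschitz bound of \cite{CM11} then gives
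$\int_I\|Du(t)\|_{L^\infty(\Omega)}^{q(p-1)}\dd t\le C\|f\|_{L^q(\Omega_T)}^q$ for every $p>1$.
\end{remark}

\begin{remark}
In contrast with \cite{MXZ}, our estimates are global, and the operator is variational and, apart from the factor in Theorem \ref{thm:factor}, independent of time. Some restriction on the time dependence is to be expected: for linear equations with complex time-dependent coefficients, maximal regularity can fail even when $q=2$, see \cite{BMV}. We do not treat different integrability exponents in time and in space.
\end{remark}

The plan of the paper is the following. Section \ref{section2} introduces the abstract setting and the Kato inequality. Section \ref{section3} contains the comparison argument and the two level estimates on which everything else rests. Theorems \ref{thm:MR} and \ref{thm:factor}--\ref{thm:sharp} are proved in Section \ref{section4}, and Theorem \ref{thm:measure} in Section \ref{section5}.

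\section{Preliminaries}\label{section2}

From now on $(X,m)$ is a $\sigma$-finite measure space, and $X_T=I\times X$ carries the product measure, denoted by $|\cdot|$. We write $\|\cdot\|_q$ for the norm of $L^q(X_T)$, $\|\cdot\|_{q,X}$ for that of $L^q(X)$, and $\langle\cdot,\cdot\rangle$ for the scalar product of $H=L^2(X)$. All functions are real valued.

A function $w\in W^{1,2}(I;H)$ is always represented so that $w(\cdot,x)$ is absolutely continuous for a.e. $x$. In particular $\partial_tw=0$ a.e. on $\{w=0\}$.

\subsection{Auxiliary results}

We use the following class of functionals, see \cite{BC91,CG}.

\begin{definition}
A convex lower semicontinuous functional $\E:H\to[0,\infty]$ with $\E(0)=0$ is a nonlinear Dirichlet form if
\begin{equation}\label{Dir}
\E\big(u-\Theta(u-v)\big)+\E\big(v+\Theta(u-v)\big)\le\E(u)+\E(v)
\end{equation}
for all $u,v\in H$ and all $\Theta\in C^1(\R)$ with $\Theta(0)=0$ and $0\le\Theta'\le1$.
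\end{definition}

\begin{lemma}\label{lem:Dir}
The functional $\E$ of Definition \ref{def:sol} is a nonlinear Dirichlet form on $L^2(\Omega)$.
\end{lemma}

\begin{proof}
Only \eqref{Dir} needs a proof. Let $u,v\in C_c^1(\Omega)$. The two functions on the left of \eqref{Dir} belong to $C_c^1(\Omega)$, and their gradients are $(1-\theta)Du+\theta Dv$ and $\theta Du+(1-\theta)Dv$, where $\theta=\Theta'(u-v)\in[0,1]$. Their increments between two points $x,y$ have the same form, with $\theta\in[0,1]$ a difference quotient of $\Theta$. Hence the convexity of $F$ and $\Psi$ gives \eqref{Dir} for $\E_0$. For general $u,v$ of finite energy, apply this to sequences $u_j\to u$, $v_j\to v$ with $\E_0(u_j)\to\E(u)$, $\E_0(v_j)\to\E(v)$, and use lower semicontinuity.
\end{proof}

We quote two known results.

\begin{lemma}\label{lem:Brezis}{\rm(cf. \cite[Chapters II and III]{Bre})}
Let $\E:H\to[0,\infty]$ be convex and lower semicontinuous, with $\E(0)=0$.
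\begin{itemize}
\item[\rm(i)] If $\E(u_0)<\infty$ and $f\in L^2(X_T)$, there is a unique $u\in W^{1,2}(I;H)$ such that $u(0)=u_0$ and $g:=f-\partial_tu\in\partial\E(u)$ for a.e. $t$. It satisfies
\begin{equation}\label{chain}
\E(u(t))-\E(u_0)=\int_0^t\langle g,\partial_tu\rangle\dd\tau\qquad\text{for all }t\in\bar I.
\end{equation}
Two such solutions satisfy $\|u(t)-\tilde u(t)\|_{2,X}\le\|u_0-\tilde u_0\|_{2,X}+\int_0^t\|f-\tilde f\|_{2,X}\dd\tau$.
\item[\rm(ii)] For $\e>0$ the resolvent $J_\e=(\mathrm{Id}+\e\,\partial\E)^{-1}$ is a contraction of $H$ with $J_\e0=0$. The functional $\E_\e(u)=\min_v\{\E(v)+\frac1{2\e}\|u-v\|_{2,X}^2\}$ is convex and of class $C^1$, and it increases to $\E$ as $\e\downarrow0$. Its gradient is $A_\e=(\mathrm{Id}-J_\e)/\e$, and $A_\e u\in\partial\E(J_\e u)$.
\end{itemize}
\end{lemma}

When $u_0=0$ we call $u$ the energy solution with datum $f$. In that case \eqref{chain} yields
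\begin{equation}\label{L2}
\int_0^t\big(\|\partial_tu\|_{2,X}^2+\|g\|_{2,X}^2\big)\dd\tau+2\E(u(t))=\int_0^t\|f\|_{2,X}^2\dd\tau .
\end{equation}

\begin{lemma}\label{lem:Burk}{\rm(cf. \cite{Bu91})}
For $1<q<\infty$ and $\alpha,\beta\in\R$ set
\[
U_q(\alpha,\beta)=\big(|\beta|-(q^*-1)|\alpha|\big)\big(|\alpha|+|\beta|\big)^{q-1}.
\]
Then $|\beta|^q-(q^*-1)^q|\alpha|^q\le q\,(1-1/q^*)^{q-1}\,U_q(\alpha,\beta)$.
\end{lemma}

\subsection{Kato inequality}

In the rest of the paper $\E$ is a nonlinear Dirichlet form. The point of the next lemma is that $\sigma$ may be chosen freely on the set $\{u=v\}$. This can fail for $\partial\E$ itself, and it is the reason for working with $A_\e$.

\begin{lemma}\label{lem:Kato}
Let $\e>0$ and $u,v\in H$. Then
\begin{equation}\label{contr}
\|J_\e u-J_\e v\|_{r,X}\le\|u-v\|_{r,X}\qquad\text{for }1\le r<\infty .
\end{equation}
If $u-v\in L^1(X)$, and $\sigma$ is measurable with $|\sigma|\le1$ and $\sigma\,(u-v)=|u-v|$, then
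\begin{equation}\label{Kato}
\int_X\sigma\,(A_\e u-A_\e v)\dd m\ge0 .
\end{equation}
\end{lemma}

\begin{proof}
Put $w=J_\e u-J_\e v$ and let $\Theta$ be as in \eqref{Dir}. By the definition of the subdifferential,
\[
\E(J_\e u-\Theta(w))\ge\E(J_\e u)-\langle A_\e u,\Theta(w)\rangle,\qquad
\E(J_\e v+\Theta(w))\ge\E(J_\e v)+\langle A_\e v,\Theta(w)\rangle .
\]
Adding and using \eqref{Dir}, we get $\langle A_\e u-A_\e v,\Theta(w)\rangle\ge0$, that is, $\langle u-v-w,\Theta(w)\rangle\ge0$.

Let $\Phi\in C^2(\R)$ be convex, with $\Phi''$ bounded and $\Phi(0)=\Phi'(0)=0$. A positive multiple of $\Phi'$ is an admissible $\Theta$, so
\[
\int_X\Phi(u-v)\dd m\ge\int_X\Phi(w)\dd m+\langle u-v-w,\Phi'(w)\rangle\ge\int_X\Phi(w)\dd m .
\]
Approximating $|\cdot|^r$ from below by such functions and using Fatou's lemma gives \eqref{contr}. Finally, $\e$ times the integral in \eqref{Kato} equals $\|u-v\|_{1,X}-\int_X\sigma w\dd m$, which is nonnegative by \eqref{contr} with $r=1$.
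\end{proof}

The regularization is removed by the following standard fact.

\begin{lemma}\label{lem:conv}
Let $u,g$ be as in Lemma \ref{lem:Brezis}\,{\rm(i)}, and let $u_\e$ solve $\partial_tu_\e+A_\e u_\e=f$ with $u_\e(0)=u_0$. Then
\begin{equation}\label{rate}
\sup_{t\in\bar I}\|u_\e(t)-u(t)\|_{2,X}^2\le\frac\e2\|g\|_2^2,
\end{equation}
and $\partial_tu_\e\to\partial_tu$ strongly in $L^2(X_T)$ as $\e\to0$.
\end{lemma}

\begin{proof}
Write $g_\e=A_\e u_\e$, so that $u_\e=J_\e u_\e+\e g_\e$. The monotonicity of $\partial\E$ gives
\[
\frac12\frac{\mathrm d}{\mathrm dt}\|u_\e-u\|_{2,X}^2=-\langle g_\e-g,J_\e u_\e-u+\e g_\e\rangle\le\e\langle g-g_\e,g_\e\rangle\le\frac\e4\|g\|_{2,X}^2,
\]
which proves \eqref{rate}. Next,
\[
\|\partial_tu_\e\|_2^2+\E_\e(u_\e(T))=\int_{X_T}f\,\partial_tu_\e+\E_\e(u_0),\qquad\E_\e(u_0)\le\E(u_0).
\]
Hence $\partial_tu_\e$ is bounded in $L^2(X_T)$ and converges weakly to $\partial_tu$. For each $\delta>0$ we have $\liminf_{\e\to0}\E_\e(u_\e(T))\ge\E_\delta(u(T))$, so this lower limit is at least $\E(u(T))$. Comparing with \eqref{chain}, we obtain $\limsup_{\e\to0}\|\partial_tu_\e\|_2\le\|\partial_tu\|_2$, and strong convergence follows.
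\end{proof}

If $m(X)<\infty$, multiply the difference of two regularized equations by $\sgn(u_\e-\tilde u_\e)$, use \eqref{Kato}, and let $\e\to0$. This shows that energy solutions satisfy
\begin{equation}\label{L1contr}
\sup_{t\in\bar I}\|u(t)-\tilde u(t)\|_{1,X}\le\|f-\tilde f\|_1 .
\end{equation}

\section{Comparison and level estimates}\label{section3}

\subsection{Comparison with a problem with bounded datum}

The following lemma replaces the Calder\'on--Zygmund decomposition. It applies to an arbitrary curve $u$, and this will allow us to reverse time.

\begin{lemma}\label{lem:CZ}
Let $\e,\lambda>0$, $u\in W^{1,2}(I;H)$ and $f=\partial_tu+A_\e u$. There is $v\in W^{1,2}(I;H)$ with $v(0)=u(0)$ such that the function $\zeta=\partial_tv+A_\e v$ and the set $B=\{u\neq v\}\subset X_T$ satisfy
\begin{equation}\label{CZ1}
|\zeta|\le\lambda\ \text{ a.e. in }X_T,\qquad|\zeta|=\lambda\ \text{ a.e. in }B,\qquad|B|<\infty,
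\end{equation}
and
\begin{equation}\label{CZ2}
\lambda|B|+\int_{X_T\setminus B}|f-\zeta|\le\int_B|f| .
\end{equation}
In particular $\lambda|B|\le\|\zeta\|_1\le\|f\|_1$.
\end{lemma}

\begin{proof}
The functional $\varphi=\lambda\|\cdot\|_{1,X}$ is convex and lower semicontinuous on $H$. If $\zeta\in\partial\varphi(w)$, then $|\zeta|\le\lambda$ and $\zeta w=\lambda|w|$ a.e. Given $z\in C(\bar I;H)$, let $\mathcal Tz$ be the solution $w$, provided by Lemma \ref{lem:Brezis}, of
\[
\partial_tw+\partial\varphi(w)\ni\partial_tu+A_\e(u-z),\qquad w(0)=0 .
\]
We have $\|\mathcal Tz(t)-\mathcal T\tilde z(t)\|_{2,X}\le\frac2\e\int_0^t\|z-\tilde z\|_{2,X}\dd\tau$. So some power of $\mathcal T$ is a strict contraction, and $\mathcal T$ has a fixed point $w\in W^{1,2}(I;H)$.

Put $v=u-w$. Then $\zeta=\partial_tv+A_\e v\in\partial\varphi(w)$ for a.e. $t$. Hence $|\zeta|\le\lambda$, and $\zeta=\lambda\sgn w$ on $B$. Since $\zeta\in L^2(X_T)$, the set $B$ has finite measure. This proves \eqref{CZ1}.

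Both $w$ and $\partial_tw$ vanish a.e. outside $B$, so they belong to $L^1(X_T)$. By \eqref{contr}, so does $A_\e u-A_\e v$. Define
\[
\sigma=\sgn w\ \text{ in }B,\qquad\sigma=-\sgn(f-\zeta)\ \text{ in }X_T\setminus B .
\]
Then $\sigma w=|w|$ and $\sigma\,\partial_tw=\partial_t|w|$ a.e. We multiply the identity $f-\zeta=\partial_tw+A_\e u-A_\e v$ by $\sigma$ and apply \eqref{Kato} at a.e. time:
\[
0\le\|w(T)\|_{1,X}\le\int_{X_T}\sigma\,(f-\zeta)\le\int_B\big(|f|-\lambda\big)-\int_{X_T\setminus B}|f-\zeta| .
\]
This is \eqref{CZ2}. The last assertion follows from \eqref{CZ1}, \eqref{CZ2} and the triangle inequality on $X_T\setminus B$.
\end{proof}

\subsection{Level estimates forward and backward in time}

For $\lambda>0$ and $\alpha,\beta\in\R$ define
\[
W_\lambda(\alpha,\beta)=\begin{cases}\beta^2-\alpha^2,&|\alpha|+|\beta|\le\lambda,\\ \lambda^2-2\lambda|\alpha|,&|\alpha|+|\beta|\ge\lambda,\end{cases}
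\qquad
M_\lambda(\alpha,\beta)=\begin{cases}0,&|\alpha|+|\beta|\le\lambda,\\ (|\beta|-\lambda)^2-\alpha^2,&|\alpha|+|\beta|\ge\lambda.\end{cases}
\]
Both functions are continuous and bounded in modulus by $C(\alpha^2+\beta^2)$, with $C$ absolute. They are related by
\begin{equation}\label{WM}
M_\lambda(\alpha,\beta)=W_\lambda(\beta,\alpha)+\beta^2-\alpha^2 .
\end{equation}

\begin{lemma}\label{lem:W}
For all $\alpha,\beta,\delta\in\R$ the following hold.
\begin{itemize}
\item[\rm(a)] $W_\lambda(\alpha,\beta)\le\lambda^2-2\lambda|\alpha|$.
\item[\rm(b)] $W_\lambda(\alpha,\beta)\le\beta^2-\alpha^2$ if $|\alpha|\le\lambda$.
\item[\rm(c)] $W_\lambda(\alpha+\delta,\beta+\delta)\le W_\lambda(\alpha,\beta)+2\lambda|\delta|$.
\end{itemize}
\end{lemma}

\begin{proof}
The two expressions that define $W_\lambda$ differ by
$(\beta^2-\alpha^2)-(\lambda^2-2\lambda|\alpha|)=\beta^2-(\lambda-|\alpha|)^2$. This is nonpositive if $|\alpha|+|\beta|\le\lambda$, and nonnegative if $|\beta|\ge\lambda-|\alpha|\ge0$, which gives (a) and (b).

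The function $\delta\mapsto W_\lambda(\alpha+\delta,\beta+\delta)$ is continuous and piecewise affine. Where $|\alpha+\delta|+|\beta+\delta|\le\lambda$, its slope is $2(\beta-\alpha)$, and in that case $|\beta-\alpha|\le\lambda$. Elsewhere its slope is $\pm2\lambda$. This gives (c).
\end{proof}

We can now prove the central estimate of the paper.

\begin{theorem}\label{thm:level}
Let $u$ be the energy solution with datum $f\in L^2(X_T)$, either for $\E$ or for one of the functionals $\E_\e$, and put $h=f-2\partial_tu$. Then for every $\lambda>0$,
\begin{equation}\label{level}
\int_{X_T}W_\lambda(f,h)\le0\qquad\text{and}\qquad\int_{X_T}M_\lambda(f,h)\le0 .
\end{equation}
\end{theorem}

\begin{proof}
\emph{Step 1: an inequality for arbitrary curves.} We claim that every $u\in W^{1,2}(I;H)$ satisfies
\begin{equation}\label{curve}
\int_{X_T}W_\lambda\big(A_\e u+\partial_tu,\;A_\e u-\partial_tu\big)\le4\,\E_\e(u(0)) .
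\end{equation}
Write $f=A_\e u+\partial_tu$ and $h=A_\e u-\partial_tu$. Take $v,\zeta,B$ from Lemma \ref{lem:CZ} and put $k=A_\e v-\partial_tv$. Almost everywhere outside $B$ we have $\partial_tu=\partial_tv$, and therefore $f-\zeta=h-k$. Since $|\zeta|\le\lambda$, parts (c) and (b) of Lemma \ref{lem:W} give
\[
W_\lambda(f,h)\le W_\lambda(\zeta,k)+2\lambda|f-\zeta|\le k^2-\zeta^2+2\lambda|f-\zeta|\qquad\text{a.e. in }X_T\setminus B .
\]
On $B$ we use part (a). Integrating, and applying first \eqref{CZ2} and then \eqref{CZ1}, we find
\begin{align*}
\int_{X_T}W_\lambda(f,h)
&\le\lambda^2|B|-2\lambda\int_B|f|+2\lambda\int_{X_T\setminus B}|f-\zeta|+\int_{X_T\setminus B}(k^2-\zeta^2)\\
&\le-\lambda^2|B|+\int_{X_T\setminus B}(k^2-\zeta^2)\;\le\;\int_{X_T}(k^2-\zeta^2).
\end{align*}
The last integral equals $-4\int_I\langle A_\e v,\partial_tv\rangle\dd t=4\E_\e(v(0))-4\E_\e(v(T))$. As $v(0)=u(0)$ and $\E_\e\ge0$, this proves \eqref{curve}.

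\emph{Step 2: the regularized equation.} Let $u$ be the energy solution for $\E_\e$. Since $\E_\e(0)=0$, \eqref{curve} is the first inequality in \eqref{level}. Now apply \eqref{curve} to the curve $t\mapsto u(T-t)$. This exchanges $f$ and $h$, so
\[
\int_{X_T}W_\lambda(h,f)\le4\,\E_\e(u(T))=4\int_I\langle A_\e u,\partial_tu\rangle\dd t=\int_{X_T}(f^2-h^2).
\]
By \eqref{WM}, this is the second inequality in \eqref{level}.

\emph{Step 3: passage to the limit.} By Lemma \ref{lem:conv}, $f-2\partial_tu_\e\to f-2\partial_tu$ strongly in $L^2(X_T)$. Since $W_\lambda$ and $M_\lambda$ are continuous and bounded by a multiple of $\alpha^2+\beta^2$, both integrals converge.
\end{proof}

\begin{corollary}\label{cor:weak}
The energy solution with datum $f\in L^1(X_T)\cap L^2(X_T)$ satisfies
$\lambda\,|\{|\partial_tu|\ge\lambda\}|\le\|f\|_1$ for all $\lambda>0$.
\end{corollary}

\begin{proof}
We have $W_{2\lambda}(f,h)\ge4\lambda^2\chi_{\{|f|+|h|\ge2\lambda\}}-4\lambda|f|$ and $2|\partial_tu|=|f-h|\le|f|+|h|$. Now integrate and use \eqref{level}.
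\end{proof}

\section{Maximal regularity estimates}\label{section4}

\subsection{The $L^q$ estimate}

We integrate \eqref{level} with respect to $\lambda$. Some care is needed, since $h$ is not yet known to belong to $L^q$.

\begin{lemma}\label{lem:int}
Let $f,h\in L^2(X_T)$ satisfy \eqref{level} for all $\lambda>0$. If $1<q\le2$, assume that $f\in L^q(X_T)$. If $q>2$, assume that the negative part of $U_q(f,h)$ is integrable. Then $U_q(f,h)\in L^1(X_T)$ and $\int_{X_T}U_q(f,h)\le0$.
\end{lemma}

\begin{proof}
For $q=2$, let $\lambda\to\infty$ in the first inequality of \eqref{level}. In the other cases write $S=|\alpha|+|\beta|$.

Let $1<q<2$. Then
\[
\int_0^\infty\lambda^{q-3}W_\lambda(\alpha,\beta)\dd\lambda
=S^{q-1}\Big[\frac Sq-\frac{2|\alpha|}{q-1}+\frac{|\beta|-|\alpha|}{2-q}\Big]=\frac{2}{q(2-q)}\,U_q(\alpha,\beta).
\]
The negative part of $W_\lambda(\alpha,\beta)$ is at most $\min\{2\lambda|\alpha|,\alpha^2\}$, whose integral against $\lambda^{q-3}\dd\lambda$ is $C(q)|\alpha|^q$. As $f\in L^q(X_T)$, we may exchange the order of integration, and the claim follows from \eqref{level}.

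Let $q>2$, and put $V_R(\alpha,\beta)=\int_0^R\lambda^{q-3}M_\lambda(\alpha,\beta)\dd\lambda$. For $R\ge S$,
\[
V_R(\alpha,\beta)=S^{q-1}\Big[\frac{|\beta|-|\alpha|}{q-2}-\frac{2|\beta|}{q-1}+\frac Sq\Big]=c_q\,U_q(\alpha,\beta),\qquad c_q=\frac2{q(q-1)(q-2)} .
\]
For finite $R$, Fubini's theorem and \eqref{level} give $\int_{X_T}V_R(f,h)\le0$. The function $\lambda\mapsto M_\lambda(\alpha,\beta)$ is positive for $0<\lambda<|\beta|-|\alpha|$ and nonpositive for all other $\lambda>0$. So $R\mapsto V_R$ starts at zero, increases and then decreases, and consequently $V_R\ge\min\{0,c_qU_q\}$. This is an integrable lower bound, and Fatou's lemma, as $R\to\infty$, completes the proof.
\end{proof}

\begin{theorem}\label{thm:abstract}
Let $\E$ be a nonlinear Dirichlet form and $1<q<\infty$. Let $u$ be the energy solution, for $\E$ or for $\E_\e$, with datum $f\in L^2(X_T)\cap L^q(X_T)$. Then
\[
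\|f-2\partial_tu\|_q\le(q^*-1)\|f\|_q .
\]
\end{theorem}

\begin{proof}
Put $h=f-2\partial_tu$. Lemma \ref{lem:Burk} shows that $U_q(f,h)\ge-C(q)|f|^q$. So Theorem \ref{thm:level} and Lemma \ref{lem:int} give $\int_{X_T}U_q(f,h)\le0$. It remains to integrate the inequality of Lemma \ref{lem:Burk}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:MR}]
Note that $\N u-\partial_tu=f-2\partial_tu$. If $f\in L^2(\Omega_T)$, then \eqref{eq:MR} follows from Lemma \ref{lem:Dir} and Theorem \ref{thm:abstract}. Otherwise take bounded $f_j\to f$ in $L^q(\Omega_T)$. The corresponding solutions converge to $u$ in $C(\bar I;L^1(\Omega))$, and their time derivatives are bounded in $L^q(\Omega_T)$. Hence these converge weakly to $\partial_tu$, and \eqref{eq:MR} follows by lower semicontinuity. The last assertion is the triangle inequality, because $\partial_tu+\N u=f$.
\end{proof}

\begin{remark}
If $g_0\in\partial\E(u_0)$, then $w\mapsto\E(u_0+w)-\E(u_0)-\langle g_0,w\rangle$ is again a nonlinear Dirichlet form. So the solution with initial value $u_0$ and datum $f\in L^2(X_T)$ satisfies $\|\partial_tu\|_q\le\frac{q^*}2\|f-g_0\|_q$.
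\end{remark}

\subsection{Measurable factors and smoothing}

\begin{proof}[Proof of Theorem \ref{thm:factor}]
Let $\psi=\partial_tu+ag$; we may assume that $\psi\in L^q(\Omega_T)$. The function $u$ is the energy solution with datum $f=g+\partial_tu\in L^2(\Omega_T)$. With $h=g-\partial_tu$ we have $(1+a)f+(a-1)h=2\psi$. Therefore
\[
|f|\le k|h|+2|\psi|,\qquad k=\frac{\Lambda-1}{\Lambda+1} .
\]
Condition \eqref{range} says exactly that $k(q^*-1)<1$. Put $S=|f|+|h|$, so that $S\le2|h|+2|\psi|$. Then $|h|-(q^*-1)|f|\ge cS-C|\psi|$, and Young's inequality gives
\[
U_q(f,h)\ge\frac c2\,S^q-C|\psi|^q ,
\]
where the positive constants depend only on $\Lambda$ and $q$. In particular the negative part of $U_q(f,h)$ is integrable. If $q\le2$, then also $f\in L^q(\Omega_T)$, because $\Omega_T$ is bounded. Lemma \ref{lem:int} now yields $\|S\|_q\le C\|\psi\|_q$, which is \eqref{eq:factor}.
\end{proof}

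\begin{proof}[Proof of Theorem \ref{thm:smooth}]
The idea is to steer the zero solution onto $u$ by a force that is controlled in $L^q$. We write $X=\Omega$. By \eqref{contr}, $A_\e$ is Lipschitz continuous on $Y=L^2(X)\cap L^q(X)$. Let $u_\e\in C^1([0,\infty);Y)$ solve $\partial_tu_\e+A_\e u_\e=0$ with $u_\e(0)=u_0$. Fix $t_0>0$, and let $z\in C^1([0,t_0);Y)$ solve
\[
\partial_tz+A_\e z=f:=\frac{u_\e-z}{t_0-t},\qquad z(0)=0 .
\]
A direct computation gives
\[
\partial_t\big(e^{t/\e}f\big)=\frac{e^{t/\e}}{\e}\,\frac{J_\e u_\e-J_\e z}{t_0-t}.
\]
By \eqref{contr} and Gronwall's lemma, $\|f(t)\|_{r,X}\le\|u_0\|_{r,X}/t_0$ for $r=2$ and $r=q$. The same argument, applied to $e^{t/\e}(u_\e(t+\tau)-u_\e(t))$, shows that $\|\partial_tu_\e(t)\|_{q,X}$ is nonincreasing in $t$.

The bound on $f$ implies that $z(t)\to u_\e(t_0)$ as $t\uparrow t_0$. Set $z=u_\e$ and $f=0$ on $[t_0,2t_0]$. Then $z$ is the energy solution for $\E_\e$ on $(0,2t_0)$ with datum $f$, and Theorem \ref{thm:abstract} gives
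\[
2t_0^{1/q}\|\partial_tu_\e(2t_0)\|_{q,X}\le\|f-2\partial_tz\|_q\le(q^*-1)\,t_0^{1/q-1}\|u_0\|_{q,X} .
\]
Since $t_0$ is arbitrary, $\|u_\e(t+\tau)-u_\e(t)\|_{q,X}\le(q^*-1)\frac\tau t\|u_0\|_{q,X}$ for all $t,\tau>0$.

Finally, $u_\e(t)\to u(t)$ in $H$. This follows from \eqref{rate} if $\E(u_0)<\infty$, and in general by density, since all the flows are contractions of $H$. By Fatou's lemma the last inequality holds for $u$. So $u$ is locally Lipschitz on $(0,\infty)$ with values in the reflexive space $L^q(X)$, and its derivative obeys the stated bound.
\end{proof}

\subsection{Optimality}

In this subsection $\N=-\Delta+\vartheta(-\Delta)^s$, and $q$ is fixed. Every $u\in C_c^\infty(\Omega_T)$ is the energy solution with datum $\partial_tu+\N u$. Call a finitely supported probability measure $\nu$ on $\R^2$ \emph{attainable} if for each $\delta>0$ there are $u\in C_c^\infty(\Omega_T)$ and a map $Z:\Omega_T\to\R^2$, with law $\nu$ under normalized Lebesgue measure, such that $\|(\partial_tu,\N u)-Z\|_q<\delta$. The Dirac mass at the origin is attainable.

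\begin{lemma}\label{lem:split}
Let $\nu$ be attainable. Replace one of its atoms by two atoms on the same horizontal or vertical line, keeping their total mass and barycenter equal to those of the original atom. Then the resulting measure $\nu'$ is attainable.
\end{lemma}

\begin{proof}
Let $u,Z$ correspond to $\nu$ and $\delta$. Let $z$ be the atom, $E=\{Z=z\}$, and let $e\in\{e_1,e_2\}$ be the direction of the splitting. Choose a two-valued $1$-periodic function $\phi$ with mean zero such that $z+\phi\,e$ takes the two new values in the right proportions. Write $y=t$ if $e=e_1$, and $y=x_1$ if $e=e_2$. As $N\to\infty$, the law of $Z_N=Z+\chi_E\,\phi(Ny)\,e$ tends to $\nu'$. So we can change $Z_N$ on a set of measure $o(1)$ to make its law equal to $\nu'$.

Pick a smooth periodic $\tilde\phi$ with mean zero, and then $\eta\in C_c^\infty(\Omega_T)$, such that $\|\chi_E\phi(Ny)-\eta\tilde\phi(Ny)\|_q<\delta$ for all $N\ge1$. Let $\Phi_1,\Phi_2$ be periodic with $\Phi_1'=\Phi_2''=\tilde\phi$, and set
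\[
w_N=N^{-1}\eta\,\Phi_1(Nt)\ \text{ if }e=e_1,\qquad w_N=-N^{-2}\eta\,\Phi_2(Nx_1)\ \text{ if }e=e_2 .
\]
Using $\|(-\Delta)^sw\|_\infty\le C\|w\|_\infty^{1-s}\|D^2w\|_\infty^s$, we find in both cases that
\[
(\partial_tw_N,\N w_N)=\eta\,\tilde\phi(Ny)\,e+O(N^{-1}+N^{2s-2})
\]
uniformly in $\Omega_T$. For large $N$, the pair $u+w_N$, $Z_N$ therefore works for $\nu'$ with error less than $3\delta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
For $q=2$, every $u\in C_c^\infty(\Omega_T)$ gives equality in \eqref{eq:MR}, by \eqref{chain}. Let $q\ne2$. For $r>1$ put
\[
\kappa=\frac{r^{q-1}-r}{r^q-1},\qquad\sigma=-\sgn(q-2),\qquad\kappa_0=\frac{|q-2|}q\in(0,1).
\]
Then $\sigma\kappa=-|\kappa|$, and $|\kappa|\to\kappa_0$ as $r\downarrow1$. Take $r$ so close to $1$ that $|\kappa|r<1$.

By Lemma \ref{lem:split}, the uniform measure on the four points $(\pm1,\pm1)$ is attainable. Let $P_j=r^j(1,\sigma)$. For $j=0,\dots,n-1$, split $P_j$ horizontally into $Q_j=r^j(\kappa,\sigma)$ and $r^j(r,\sigma)$, and then split the latter point vertically into $Q_j'=r^{j+1}(1,\sigma\kappa)$ and $P_{j+1}$. The fraction of the mass of $P_j$ that reaches $P_{j+1}$ is
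\[
\frac{1-\kappa}{r-\kappa}\cdot\frac{1-\kappa r}{r(1-\kappa)}=r^{-q},
\]
by the choice of $\kappa$. Let $\nu_n$ be the attainable measure obtained in this way. The atoms $Q_j,Q_j'$ contribute $cn$ to $\int|z|^q\dd\nu_n$, with $c=c(q,r)>0$. The remaining four atoms contribute $2^{q/2}$. At each $Q_j$ and $Q_j'$ we have $|z_1-z_2|=\frac{1+|\kappa|}{1-|\kappa|}|z_1+z_2|$. Letting $\delta\to0$, then $n\to\infty$, and finally $r\downarrow1$, we see that the best constant in \eqref{eq:MR} is at least
\[
\frac{1+\kappa_0}{1-\kappa_0}=q^*-1 .
\]

If \eqref{range} fails, then $\kappa_0\ge\Lambda^{-1}$. Let $u,Z$ correspond to $\nu_n$ and $\delta$. Define $a=\kappa_0$ where $Z$ is one of the $Q_j$, $a=1/\kappa_0$ where $Z$ is one of the $Q_j'$, and $a=1$ elsewhere. On the first two sets, $|Z_1+aZ_2|\le\Lambda\,\big|\kappa_0-|\kappa|\big|\,|Z|$. If \eqref{eq:factor} held with a constant $C$ independent of $a$, then letting $\delta\to0$ and $n\to\infty$ would give $1\le C\Lambda\,\big|\kappa_0-|\kappa|\big|$. This is false for $r$ close to $1$.
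\end{proof}

\section{Estimates for measure data}\label{section5}

We finish with the proof of Theorem \ref{thm:measure}. Here $X=\Omega$.

\subsection{Weak type estimate}

\begin{proof}[Proof of Theorem \ref{thm:measure}\,{\rm(i)} and {\rm(ii)}]
Let $f_j$ be the data that define $u$. By \eqref{rate} we can choose $\e_j\to0$ so fast that the energy solutions $u_j$ for $\E_{\e_j}$ with data $f_j$ still converge to $u$ a.e. Fix $\lambda>0$, and let $v_j,\zeta_j$ be given by Lemma \ref{lem:CZ} applied to $u_j$. Along a subsequence, $\zeta_j\overset*\rightharpoonup\zeta$ in $L^\infty(\Omega_T)$, where $|\zeta|\le\lambda$ and $\|\zeta\|_1\le\|\mu\|$. Let $\hat v_j$ and $v$ be the energy solutions for $\E$ with data $\zeta_j$ and $\zeta$.

By \eqref{L2}, both $\|\partial_t\hat v_j\|_2$ and $\sup_t\E(\hat v_j(t))$ are bounded. The compactness assumption and the Arzel\`a--Ascoli theorem show that a subsequence of $\hat v_j$ converges in $C(\bar I;L^1(\Omega))$. Its limit is $v$, because the monotonicity of $\partial\E$ gives
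\[
\frac12\|\hat v_j(t)-v(t)\|_{2,X}^2\le\int_0^t\int_\Omega(\zeta_j-\zeta)(\hat v_j-v)\dd x\dd\tau\longrightarrow0 .
\]
Moreover, $\sup_t\|v_j(t)-\hat v_j(t)\|_{2,X}^2\le\frac{\e_j}2\|\zeta_j\|_2^2\to0$ by \eqref{rate} and \eqref{L2}. So $v_j\to v$ a.e. along a further subsequence, and Fatou's lemma yields
\[
\lambda\,|\{u\ne v\}|\le\liminf_{j\to\infty}\lambda\,|\{u_j\ne v_j\}|\le\|\mu\| .
\]
This proves (i).

For $n\in\mathbb Z$, let $v^n$ be the function given by (i) at level $2^n$. For a.e. $x$, almost every $t$ with $u(t,x)=v^n(t,x)$ is a density point of this coincidence set and a point of differentiability of $v^n(\cdot,x)$. At such a point $\partial_t^{\rm ap}u$ exists and equals $\partial_tv^n$. The sets $\{u=v^n\}$ cover $\Omega_T$ up to a null set, so $\partial_t^{\rm ap}u$ is defined a.e. Corollary \ref{cor:weak}, applied to $v^n$, gives
\[
|\{|\partial_t^{\rm ap}u|\ge\lambda\}|\le|\{u\ne v^n\}|+|\{|\partial_tv^n|\ge\lambda\}|\le2^{-n}\|\mu\|+\lambda^{-1}\|\mu\| .
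\]
Letting $n\to\infty$ proves \eqref{eq:weak}.
\end{proof}

\subsection{Oscillation estimate}

\begin{proof}[Proof of Theorem \ref{thm:measure}\,{\rm(iii)}]
Let $v^n$ be as above. By \eqref{L2} and part (i), $\|\partial_tv^n\|_2^2\le2^n\|\mu\|$. Let $\mathbf M$ be the uncentered Hardy--Littlewood maximal operator in the variable $t$, and put
\[
E_n=\{u=v^n\}\cap\{\mathbf M(\partial_tv^n)\le2^n\},\qquad\tilde E_n=\bigcap_{k\ge n}E_k .
\]
The $L^2$ bound for $\mathbf M$ gives $|\Omega_T\setminus E_n|\le C2^{-n}\|\mu\|$. Summing, we get $|\Omega_T\setminus\tilde E_n|\le2C2^{-n}\|\mu\|$. The sets $\tilde E_n$ increase with $n$. Define
\[
G(t,x)=\inf\{2^n:(t,x)\in\tilde E_n\},
\]
with $\inf\emptyset=\infty$. Then $\{G\le2^n\}=\tilde E_n$, which gives the weak type bound for $G$.

Let $x$ be such that all the functions $v^n(\cdot,x)$ are absolutely continuous; this holds for a.e. $x$. If $2^n\ge\max\{G(t,x),G(\tau,x)\}$, then $(t,x)$ and $(\tau,x)$ both lie in $E_n$, and therefore
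\[
|u(t,x)-u(\tau,x)|=|v^n(t,x)-v^n(\tau,x)|\le\mathbf M(\partial_tv^n)(t,x)\,|t-\tau|\le2^n|t-\tau| .
\]
Taking the infimum over these $n$ gives \eqref{eq:osc}.
\end{proof}

\end{document}
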